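# The convex domain of maximal shear stress: exact solution in the plane and uniqueness in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sharp constant in the inequality $\|\nabla u_\Omega\|_\infty\le C|\Omega|^{1/2}$ for the torsion function of a planar convex domain, and we find the unique extremal shape. Both are given by formulas involving the second eigenfunction of the half-Laplacian on an interval. In every dimension, under a volume or a perimeter constraint, we prove that the maximizer is unique and characterize it by an overdetermined problem. For the volume constraint we also prove a stability estimate and show that the sharp constant tends to $1/(\pi\sqrt e)$ as the dimension grows.

## 1. Introduction

For a bounded open set $\Omega\subset\mathbb R^d$, $d\ge2$, the torsion function $u_\Omega$ solves $-\Delta u_\Omega=1$ in $\Omega$ with zero Dirichlet data. We extend it by zero. In Saint-Venant's theory, $\|\nabla u_\Omega\|_\infty$ is the maximal shear stress in a twisted rod, and the points where it is attained are called *fail points*.

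Let $F$ be the volume or the perimeter, and let $k=d$ or $k=d-1$ be its degree of homogeneity. We study
$$C_F=\sup\Big\{\frac{\|\nabla u_\Omega\|_\infty}{F(\Omega)^{1/k}}:\ \Omega\subset\mathbb R^d\text{ bounded, open, convex}\Big\}.$$
For the volume we write $C_d$. This is also the best constant in the Hermite–Hadamard inequality $\int_\Omega w\le C_d|\Omega|^{1/d}\int_{\partial\Omega}w$ for nonnegative subharmonic functions on convex domains [2].

### Previous results

Let $\omega_d$ be the volume of the unit ball.

- Beck et al. [2] proved $C_d\le\omega_d^{-1/d}d^{-1/2}$. Together with examples of Lu and Steinerberger [12], this places the limit points of $C_d$ in $[1/(2\sqrt{\pi e}),\,1/\sqrt{2\pi e}]$.
- Hoskins and Steinerberger [9] proved $C_2<(2\pi)^{-1/2}=0.3989\ldots$ and found numerically a domain with ratio about $0.358$.
- Burdzy, Ftouhi and Mariano [5] proved that planar maximizers exist for both constraints, are $C^1$, and have a segment in their boundary.
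- Van den Berg, Bucur and Nahon [3] extended this to all dimensions. They also showed that some volume maximizer and every perimeter maximizer is axially symmetric, and that planar perimeter maximizers are closed under Minkowski combinations.

These works leave open the sharp constant, the extremal shape and uniqueness, even in the plane.

### New results

Let $\Lambda=(-d^2/dx^2)^{1/2}$ and $I=(-1,1)$. Let $(\lambda,\varphi)$ be the second eigenpair of
$$\Lambda\varphi=\lambda\varphi\ \text{ in } I,\qquad \varphi=0\ \text{ outside } I .$$
The eigenvalue is simple, and $\varphi$ is odd and can be taken positive on $(0,1)$ [1, §5]. Moreover $\varphi\in C^{1/2}(\mathbb R)$ [13] and $2.75475<\lambda<2.75476$ [11]. Put
$$v(x)=\int_x^\infty\varphi(t)\,dt,\qquad f(z)=\frac1\pi\int_{-1}^1\frac{v(t)}{t-z}\,dt .\tag{1}$$

**Theorem A.** *The function $f$ maps the upper half-plane conformally onto a bounded convex domain $K_*$. Every bounded convex domain $\Omega\subset\mathbb R^2$ satisfies*
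$$\|\nabla u_\Omega\|_\infty\le C_2|\Omega|^{1/2},\qquad C_2=\frac1\lambda\left(\frac{\int_0^1 t\varphi(t)(1-t^2)^{-1}\,dt}{\pi\int_0^1t\varphi(t)\,dt}\right)^{1/2},$$
*with equality if and only if $\Omega$ is similar to $K_*$. One has $0.3580<C_2<0.3583$.*

*The boundary of $K_*$ consists of a segment, whose midpoint is the only fail point, and an analytic arc of positive curvature. It is $C^{1,1/2}$, and the curvature tends to infinity at both ends of the arc.*

Numerically, $C_2\approx0.35813$, and $K_*$ is similar to the image of the upper half of the unit disc under
$$\zeta\mapsto\zeta-0.4146\,\zeta^3+0.0512\,\zeta^5-0.0020\,\zeta^7+\cdots .$$

For the general result, let $\mathbb H=\{x_d>0\}$. For a bounded open set $\Omega\subset\mathbb H$, not necessarily convex, put
$$G(\Omega)=\limsup_{s\downarrow0}\frac{u_\Omega(se_d)}{s}.$$
Let $\mathcal K$ be the class of bounded open convex sets $K\subset\mathbb H$ that contain $B_r(0)\cap\mathbb H$ for some $r>0$. For $K\in\mathcal K$, let $\Gamma=\Gamma_K=\partial K\cap\mathbb H$, and let $P_K$ be the Poisson kernel of $K$ with pole at $0$. Write $a=a_K$ and $b=b_K$ for the inner normal derivatives of $u_K$ and $P_K$.

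**Theorem B.** *Let $d\ge2$ and let $F$ be the volume or the perimeter. There is a set $K_F\in\mathcal K$ with the following properties.*

1. *The convex maximizers for $C_F$ are exactly the sets similar to $K_F$.*
2. *For the volume, $K_F$ is, up to dilation, the only set in $\mathcal K$ for which $ab$ is constant a.e. on $\Gamma$. For the perimeter, it is, up to dilation, the only $C^{1,1}$ set in $\mathcal K$ for which $ab$ is a constant multiple of the mean curvature a.e. on $\Gamma$.*
3. *Every bounded open $\Omega\subset\mathbb H$ satisfies $G(\Omega)\le C_FF(\Omega)^{1/k}$.*
4. *For the volume, if $\Omega\subset\mathbb H$ is bounded and open and $|\Omega|=|K_F|$, then*
$$G(\Omega)\le C_d|\Omega|^{1/d}\left(1-\frac{d-1}{d^2}\,\frac{|\Omega\setminus K_F|^2}{|\Omega|^2}\right).$$

By part 3, the sharp bound at a boundary point needs only a supporting hyperplane at that point. Part 4, applied to a convex set with a fail point at $0$, is a stability estimate for the original problem. We do not obtain a formula for $K_F$ outside the case of Theorem A.

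**Theorem C.** $\displaystyle\lim_{d\to\infty}C_d=\frac1{\pi\sqrt e}$.

Section 3 shows that any solution of the overdetermined problem in part 2 is the unique global maximizer. Section 4 solves that problem explicitly in the plane. Section 5 shows that a convex maximizer solves it in every dimension, even though only convex perturbations are allowed. Section 6 proves Theorem C and derives a sharp Nash inequality.

## 2. Preliminaries

We use the following results of [3, Theorems 1 and 4]. The planar case of (F2) is due to [5].

**(F1)** For a bounded convex domain $\Omega$, the function $u_\Omega|_{\overline\Omega}$ is differentiable at each boundary point, and $\|\nabla u_\Omega\|_\infty$ is attained at a boundary point that is not a corner. Thus, after a rigid motion, $\Omega\subset\mathbb H$ and $\|\nabla u_\Omega\|_\infty=G(\Omega)$.

**(F2)** The supremum $C_F$ is attained. A maximizer, positioned as in (F1), belongs to $\mathcal K$ and has $C^1$ boundary.

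Theorems A and C do not use (F2). Standard facts about convex bodies can be found in [14].

The functional $G$ is monotone under inclusion, and $G(t\Omega)=tG(\Omega)$. For $K\in\mathcal K$ with Green function $g_K$, we have $P_K=\lim_{s\downarrow0}g_K(se_d,\cdot)/s$. We extend $P_K$ by zero. It is monotone in $K$, and
$$P_K\le P_{\mathbb H}=\frac{2x_d}{d\omega_d|x|^d},\qquad \lim_{x\to0}\frac{P_K}{P_{\mathbb H}}=1,\qquad P_{tK}(tx)=t^{1-d}P_K(x).\tag{2}$$
By the exterior ball condition, $u_K$ is Lipschitz and $P_K$ is Lipschitz away from $0$.

For a unit vector $\nu$, define
$$m_w(x,\nu,r)=\frac{2}{\omega_dr^{d+1}}\int_{|y|=r}w(x+y)\,(y\cdot\nu)_+\,dS(y).$$

**Lemma 1.** *Let $K\in\mathcal K$ and $w\in\{u_K,P_K\}$. Suppose that $K$ has a unique inner normal $\nu$ at $x\in\Gamma$, and write $m(r)=m_w(x,\nu,r)$. Then $\alpha=\lim_{r\to0}m(r)$ exists and*
$$w(x+y)=\alpha\,(y\cdot\nu)_++o(|y|).$$
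*Moreover, for $0<r<x_d$ and $|y|<r/2$, with $C$ depending only on $d$,*
$$w(x+y)\le\big[(1+C|y|/r)\,m(r)+r/2\big]\,(y\cdot\nu)_+ .\tag{3}$$
*In particular $\alpha\le m(r)+r/2$.*

*Proof.* Write $y_\nu=y\cdot\nu$. Let $h$ be harmonic in the half-ball $\{|y|<r,\ y_\nu>0\}$ with boundary values $w(x+\cdot)$. These values vanish on the flat side. Since $\Delta w\ge-1$ in distributions, $w(x+y)\le h(y)+y_\nu(r-y_\nu)/2$. Odd reflection and Poisson's formula give $h(y)\le(1+C|y|/r)m(r)y_\nu$ for $|y|<r/2$. This proves (3).

Put $\alpha=\limsup_{y\to0,\,y_\nu>0}w(x+y)/y_\nu$. Then $\alpha\le m(r)+r/2$ by (3), and $\limsup_{r\to0}m(r)\le\alpha$ by the definition of $m$. So $m(r)\to\alpha$.

The functions $w(x+ry)/r$ are locally uniformly Lipschitz as $r\to0$. Any subsequential limit is nonnegative, harmonic in $\{y_\nu>0\}$, and zero elsewhere. It is therefore a multiple of $(y_\nu)_+$, and the multiple is $\lim m(r)=\alpha$. ∎

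Thus $a$ and $b$ are defined a.e. on $\Gamma$ and are bounded. If $K$ is $C^1$, they are defined everywhere on $\Gamma$. In that case, since $m_w$ is continuous in $(x,\nu)$ and monotone in $w$, Lemma 1 gives the following at each $x_0\in\Gamma$ with inner normal $\nu_0$.

**(S1)** The functions $a$ and $b$ are upper semicontinuous at $x_0$.

**(S2)** $u_K(x)\le(a(x_0)+o(1))\operatorname{dist}(x,\partial K)$ as $x\to x_0$. To see this, apply (3) at a boundary point nearest to $x$.

**(S3)** If $A\in\mathcal K$, $A\subset K$, and $A$ has a unique inner normal $\nu$ at $x\in\Gamma_A$, then $b_A(x)\le m_{P_K}(x,\nu,r)+r/2$. Hence $b_A(x)\le b_K(x_0)+o(1)$ as $(x,\nu)\to(x_0,\nu_0)$, uniformly in $A$.

Finally, let $K\in\mathcal K$ be arbitrary. Let $h$ be the harmonic function in $K$ with bounded Borel data $\psi$ on $\Gamma$ and zero data on $\partial K\setminus\Gamma$. Then
$$\partial_dh(0)=\int_\Gamma\psi\,b\,dS.\tag{4}$$
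Indeed, harmonic measure at $se_d$ has density $\partial_\nu g_K(se_d,\cdot)$ [7]. The ratio $g_K(se_d,\cdot)/(sP_K)$ tends to $1$ uniformly on a small half-sphere about $0$, and hence outside it by the maximum principle. Applying (4) to $u_K-u_A$ gives
$$G(K)-G(A)=\int_{\Gamma_A}u_K\,b_A\,dS\qquad(A,K\in\mathcal K,\ A\subset K).\tag{5}$$

## 3. A calibration

Fix $K\in\mathcal K$, with outer normal $n$. The only supporting hyperplane through $0$ is $\partial\mathbb H$, so $\xi\cdot n>0$ for $\xi\in\Gamma$. Put $d\sigma=(\xi\cdot n)\,dS$ on $\Gamma$. Each $x\in\mathbb H$ can be written uniquely as $x=t\xi$ with $t>0$ and $\xi\in\Gamma$. In these coordinates $K=\{t<1\}$ and $dx=t^{d-1}\,dt\,d\sigma$.

The next inequality is a one-sided, integrated form of Hadamard's variational formula.

**Proposition 2.** *We have $G(K)=\int_\Gamma ab\,d\sigma$. Every bounded open $\Omega\subset\mathbb H$ satisfies*
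$$G(\Omega)\le\int_0^\infty\!\!\int_\Gamma\mathbf 1_\Omega(t\xi)\,a(\xi)b(\xi)\,d\sigma(\xi)\,dt.\tag{6}$$

*Proof.* Let $\Omega_t=\Omega\cap tK$ and $\gamma(t)=G(\Omega_t)$. Then $\gamma$ is nondecreasing, $0\le\gamma(t)\le tG(K)$, and $\gamma(t)=G(\Omega)$ for large $t$.

Fix $s>t$. The function $w=u_{\Omega_s}-u_{\Omega_t}$ is bounded and harmonic in $\Omega_t$, and $\partial\Omega_t\subset\partial\Omega\cup(\Omega\cap t\Gamma)$. On the part in $\partial\Omega$, the function $w$ tends to zero outside a polar set. On $\Omega\cap t\Gamma$, its upper limit is at most $u_{sK}$.

Let $h\ge0$ be the harmonic function in $tK$ with boundary data $u_{sK}\mathbf 1_{\Omega\cap t\Gamma}$. It attains these data on the relatively open set $\Omega\cap t\Gamma$. The maximum principle gives $w\le h$ in $\Omega_t$, and $w=0\le h$ on $tK\setminus\Omega$. By (4) and scaling,
$$\gamma(s)-\gamma(t)\le\int_{\Omega\cap t\Gamma}u_{sK}\,b_{tK}\,dS=\frac{s^2}{t}\int_\Gamma\mathbf 1_\Omega(t\xi)\,u_K(t\xi/s)\,b(\xi)\,dS.\tag{7}$$
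Since $u_K$ is Lipschitz, $\gamma$ is locally Lipschitz. By Lemma 1, for a.e. $\xi$,
$$u_K(t\xi/s)=(1-t/s)\,a(\xi)\,\xi\cdot n+o(s-t).$$
Dominated convergence gives $\gamma'(t)\le\int_\Gamma\mathbf 1_\Omega(t\xi)\,ab\,d\sigma$ for a.e. $t$. Integrating proves (6).

For $\Omega=K$ and $s\le1$, (7) is an equality by (5). This gives the formula for $G(K)$. ∎

Put $H_F=1$ for the volume. For the perimeter, assume that $K$ is $C^{1,1}$ and put $H_F=H$, the sum of the principal curvatures. Since $x\cdot n=0$ on $\partial K\setminus\Gamma$, the divergence theorem and Minkowski's formula give, respectively,
$$\int_\Gamma H_F\,d\sigma=kF(K).\tag{8}$$
Call $K$ *critical for $F$* if $ab=cH_F$ a.e. on $\Gamma$ for some $c>0$. For the perimeter this includes the requirement that $K$ be $C^{1,1}$. By Proposition 2 and (8), a critical set satisfies
$$G(K)=c\,kF(K).\tag{9}$$

**Proposition 3.** *Let $K$ be critical for $F$. Let $\Omega\subset\mathbb H$ be bounded and open with $F(\Omega)=F(K)$. Then $G(\Omega)\le G(K)$, and equality implies $|\Omega\triangle K|=0$. For the volume, with $\delta=|\Omega\setminus K|/|K|$,*
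$$G(\Omega)\le G(K)\Big(1-\frac{d-1}{d^2}\delta^2\Big).$$

*Proof.* Define a measure on $\mathbb H$ by $d\mathfrak m=t^{k-1}H_F(\xi)\,dt\,d\sigma$. Then $\mathfrak m(K)=F(K)$ by (8). We claim that $\mathfrak m(\Omega)\le F(\Omega)$.

For the volume, $\mathfrak m$ is Lebesgue measure. For the perimeter, consider the unit field $N(t\xi)=n(\xi)$. It is locally Lipschitz in $\mathbb H$, and $\operatorname{div}N=H(\xi)/t$. Hence $d\mathfrak m=\operatorname{div}N\,dx$. Apply the Gauss–Green theorem to $\Omega\cap\{x_d>\varepsilon\}$, whose perimeter is at most that of $\Omega$, and let $\varepsilon\to0$. With $\partial^*\Omega$ the reduced boundary, this gives
$$\mathfrak m(\Omega)\le F(\Omega)-\int_{\mathbb H\cap\partial^*\Omega}(1-N\cdot n_\Omega)\,dS,\tag{10}$$
which proves the claim.

Proposition 2 says that $G(\Omega)\le c\int_\Omega t^{1-k}\,d\mathfrak m$, with equality for $K$. The function $t^{1-k}-1$ is nonnegative in $K$ and nonpositive outside. Therefore
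$$\frac{G(K)-G(\Omega)}{c}\ \ge\ F(\Omega)-\mathfrak m(\Omega)+\int_{\Omega\triangle K}|t^{1-k}-1|\,d\mathfrak m\ \ge\ 0.$$

Suppose that equality holds. The measure $\mathfrak m$ has positive density a.e., because in the perimeter case $cH=ab>0$ by Hopf's lemma. So $|\Omega\triangle K|=0$ if $k>1$.

The case $k=1$ is the planar perimeter. There (10) gives $D\mathbf 1_\Omega=-N|D\mathbf 1_\Omega|$ in $\mathbb H$. In the $C^1$ coordinates $(t,\xi)$, the function $\mathbf 1_\Omega$ is thus a.e. independent of $\xi$ and nonincreasing in $t$. Hence $\Omega$ agrees a.e. with a dilate of $K$. The dilation factor is $1$ because the perimeters agree.

For the stability estimate, note that $t^{1-d}$ is decreasing. Replacing $\Omega\cap K$ by $\{t^d<1-\delta\}$, and $\Omega\setminus K$ by $\{1\le t^d<1+\delta\}$, can only increase its integral. So
$$\frac{G(\Omega)}{G(K)}\le(1-\delta)^{1/d}+(1+\delta)^{1/d}-1\le1-\frac{d-1}{d^2}\delta^2.$$
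The last step uses $\binom{1/d}{2j}<0$ for all $j\ge1$. ∎

**Corollary 4.** *If some $K\in\mathcal K$ is critical for $F$, then Theorem B holds with $K_F=K$, and $C_F=G(K)/F(K)^{1/k}$.*

*Proof.* By (F1), scaling and Proposition 3, $C_F\le G(K)/F(K)^{1/k}$. The reverse inequality holds because $G(K)\le\|\nabla u_K\|_\infty$. Parts 3 and 4 follow.

A convex maximizer, positioned as in (F1) and rescaled, agrees with $K$ a.e. and hence equals $K$. If $K'$ is critical and $F(K')=F(K)$, applying Proposition 3 in both directions gives $G(K')=G(K)$, and so $K'=K$. ∎

## 4. The plane: proof of Theorem A

Let $Tw(x)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{w(t)}{x-t}\,dt$ be the Hilbert transform, so that $\Lambda w=Tw'$.

The function $v$ in (1) is even, belongs to $C^{1,1/2}(\mathbb R)$, vanishes outside $I$, and satisfies $v'<0$ on $(0,1)$. Put
$$q=\Lambda v,\qquad M=\int v=2\int_0^1t\varphi(t)\,dt .$$
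By Privalov's theorem, $f$ is $C^{1,1/2}$ up to the real line. There
$$\operatorname{Im}f=v,\qquad f'=-q+iv'.$$
Also $f$ is holomorphic at infinity, with $f(z)=-M/(\pi z)+O(|z|^{-3})$.

In $I$ we have $q'=-\Lambda\varphi=\lambda v'$. Hence
$$q=\lambda v-\mu\ \text{ on }[-1,1],\qquad \mu=-q(1)=\frac2\pi\int_0^1\frac{t\varphi(t)}{1-t^2}\,dt>0.\tag{11}$$
Thus $\operatorname{Re}(f'-i\lambda f)=\mu$ on $I$. By reflection, $f'-i\lambda f$ extends holomorphically across $I$. Solving a linear differential equation shows that $f$ does too.

For $|x|>1$,
$$q(x)=-\frac1\pi\int\frac{v(t)}{(x-t)^2}\,dt .$$
So $q$ is negative, strictly increasing and concave on $[1,\infty)$. Also $q(0)=\frac1\pi\int(v(0)-v(t))\,t^{-2}\,dt>0$. It follows that $f'\ne0$ on $\mathbb R$.

### Step 1. The image is convex

Let $h=q-\lambda v+\mu$. This function is even and bounded, zero on $[-1,1]$, and positive elsewhere. Apply $\Lambda$ to $h$ and use $\Lambda q=-v''$. In $I$ this gives
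$$v''=-\lambda q+r,\qquad r(x)=\frac1\pi\int_{|t|>1}\frac{h(t)}{(x-t)^2}\,dt .$$
The function $r$ is positive, even and convex, so $r'\ge0$ on $[0,1)$. By concavity, $h(t)\ge h(2)(t-1)$ on $[1,2]$. Hence $r(x)\to\infty$ as $x\to1$.

The signed curvature of the arc $f(I)$ is $W/|f'|^3$, where
$$W=\operatorname{Im}(\overline{f'}f'')=\lambda v'^2-qv''=\lambda(v'^2+q^2)-qr .$$
Differentiating and using $q'=\lambda v'$, we find
$$W'=\lambda v'r-qr'.$$
On $[0,1]$ the function $q$ is strictly decreasing and has a single zero $x_0\in(0,1)$. On $[x_0,1)$ we have $q\le0$, so $W>0$. On $[0,x_0]$ we have $W'\le0$, so $W\ge W(x_0)>0$. Since $W$ is even, the curvature is positive on all of $I$. It tends to infinity at $\pm1$, because $q\to-\mu$ and $r\to\infty$.

For $|x|\ge1$, $f$ is real and $f'>0$. This part of the line, together with $\infty$, is mapped onto a segment centred at $0$. On $I$, the argument of $f'$ increases strictly from $0$ to $2\pi$, since $\operatorname{Im}f'$ vanishes there only at $0$.

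Thus $f(\mathbb R\cup\{\infty\})$ is a regular closed $C^{1,1/2}$ curve whose tangent turns monotonically through $2\pi$. It is therefore a convex Jordan curve. By the argument principle, $f$ maps $\mathbb H$ conformally onto its interior $K_*$, and $K_*\in\mathcal K$.

### Step 2. The image is critical

Write $z=x+iy$. The function $P_{K_*}\circ f$ is positive and harmonic in $\mathbb H$ and vanishes on $\mathbb R$. By (2) and the expansion of $f$ at infinity, it equals $y/M$. Hence
$$b\circ f=\frac1{M|f'|}.\tag{12}$$

The function $u_{K_*}\circ f+\frac12(\operatorname{Im}f)^2$ is bounded and harmonic, so it is the Poisson integral of $v^2/2$. Differentiating in $y$ at $y=0$ gives
$$(a\circ f)\,|f'|=vq-T(vv')\qquad\text{on }\mathbb R.$$

Since $v'=0$ outside $I$, (11) implies $\lambda vv'=qv'+\mu v'$ on the whole line. The function $(f')^2$ belongs to the Hardy space $H^2$ and has boundary values $q^2-v'^2-2iqv'$. Therefore $2T(qv')=q^2-v'^2$. Combining these identities,
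$$\lambda\,(a\circ f)\,|f'|=(\lambda v-\mu)\,q-\tfrac12(q^2-v'^2)\qquad\text{on }\mathbb R.\tag{13}$$
On $I$, the right side equals $\frac12(q^2+v'^2)=\frac12|f'|^2$. With (12), this gives
$$ab=\frac1{2\lambda M}\qquad\text{on }\Gamma.$$
So $K_*$ is critical for the area. By Corollary 4 it is the unique maximizer up to similarity.

### Step 3. The constant and the fail point

For $|x|>1$, (13) reads $a\circ f=(\mu+q/2)/\lambda$. Letting $x\to\infty$ gives $G(K_*)=\mu/\lambda$. By (9), also $G(K_*)=|K_*|/(\lambda M)$. Therefore
$$C_2=\frac{|K_*|^{1/2}}{\lambda M}=\frac1\lambda\sqrt{\frac\mu M},\tag{14}$$
which is the stated formula. The numerical bounds are proved in the Appendix.

Any fail point of $K_*$ can be moved to $0$ as in (F1). By Proposition 3, this rigid motion maps $K_*$ onto itself. So the point is the midpoint of the only maximal segment in $\partial K_*$. ∎

## 5. Every dimension: proof of Theorem B

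By Corollary 4, it suffices to show that the maximizer in (F2) is critical. Cutting off small caps gives an inequality at exposed points. A convexity property of $ab$ extends it to all of $\Gamma$, and an integral identity then forces equality.

### 5.1. Convexity along faces

The next lemma is in the spirit of Borell's concavity theorems for Green potentials [4]. The proof uses the concavity maximum principle of Korevaar and Kennington [10].

**Lemma 5.** *For $K\in\mathcal K$, the function $1/P_K$ is convex in $K$.*

*Proof.* Write $P=P_K$ and $w=1/P$. Fix $\varepsilon>0$ and put $Q=(1+\varepsilon)P+\varepsilon u_K$. For $x,y\in K$ and $t\in[0,1]$, set
$$z=(1-t)x+ty,\qquad \mathcal M=\big((1-t)w(x)+tw(y)\big)^{-1}.$$
It suffices to prove $\mathcal M\le Q(z)$. Suppose that $\sup(\mathcal M-Q(z))>0$. Take a maximizing sequence converging to some $(x,y,t)\in\overline K\times\overline K\times[0,1]$.

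The function $|x|^d/x_d$ is convex on $\mathbb H$. By (2), $\mathcal M\le P_{\mathbb H}(z)$, and $P_{\mathbb H}\le Q$ near $0$. So the limit point $z$ is not $0$.

In each of the following cases $\limsup\mathcal M\le P(z)$, which is impossible.

- If $t=0$, use $\mathcal M\le P(x)/(1-t)$.
- If $0<t<1$ and $y=0$, use the same bound and $P(x)/(1-t)\le P((1-t)x)$. The latter follows from $s^{d-1}P_K(sx)=P_{K/s}(x)\ge P_K(x)$ for $0<s\le1$.
- If $0<t<1$ and $y\in\partial K\setminus\{0\}$, use $\mathcal M\le P(y)/t\to0$.

By symmetry between $x$ and $y$, the maximum is attained with $x,y\in K$ and $0<t<1$. The first-order conditions give $\nabla w(x)=\nabla w(y)=:p$. For small $e\in\mathbb R^d$, define
$$U(e)=(1-t)\,w\big(x+\mathcal Mw(x)e\big)+t\,w\big(y+\mathcal Mw(y)e\big).$$
Since $w\Delta w=2|\nabla w|^2$, we have $\nabla U(0)=p$ and $\Delta U(0)=2|p|^2/U(0)$. Thus $\Delta(1/U)(0)=0$. The function $1/U(e)-Q(z+e)$ has a maximum at $e=0$, but its Laplacian there is $\varepsilon>0$. This is a contradiction. ∎

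Suppose now that $K\in\mathcal K$ is $C^1$. For $x\in\Gamma$, let $\Sigma(x)$ be the intersection of $\overline K$ with the tangent hyperplane at $x$. The tangent hyperplane at each point of $\partial K\setminus\Gamma$ is $\partial\mathbb H$. So the face $\Sigma(x)$ is a compact convex subset of $\Gamma$.

**Lemma 6.** *The function $1/(ab)$, with values in $(0,\infty]$, is convex on each face $\Sigma(x)$.*

An analogous property of capacitary potentials was used for Bernoulli problems by Henrot and Shahgholian [8].

*Proof.* Let $x_0,x_1$ be points of the face at which $ab>0$, and let $\nu$ be the common inner normal. For $s_0,s_1>0$, let $x_t$ and $s_t$ be the linear interpolations. Write $a_t=a(x_t)$ and $b_t=b(x_t)$.

The function $\sqrt{u_K}$ is concave (Makar-Limanov for $d=2$, and [4, 10] in general). Apply this fact and Lemma 5 to the points $x_i+\varepsilon s_i\nu$, and let $\varepsilon\to0$. We obtain
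$$\sqrt{a_ts_t}\ge(1-t)\sqrt{a_0s_0}+t\sqrt{a_1s_1},\qquad \frac1{b_ts_t}\le\frac{1-t}{b_0s_0}+\frac t{b_1s_1}.$$
Choose $s_i=a_i$ in the first inequality and $s_i=b_i^{-1/2}$ in the second. This gives
$$a_t\ge(1-t)a_0+ta_1,\qquad b_t^{-1/2}\le(1-t)b_0^{-1/2}+tb_1^{-1/2}.$$
The lemma follows because $(\beta,a)\mapsto\beta^2/a$ is convex on $(0,\infty)^2$, increasing in $\beta$ and decreasing in $a$. ∎

### 5.2. Cutting off caps

Let $K$ be the maximizer from (F2). Put $c=G(K)/(kF(K))$ and $\Theta=ab/c$. The function $\Theta$ is bounded and upper semicontinuous on $\Gamma$. By Proposition 2,
$$\int_\Gamma\Theta\,d\sigma=kF(K).\tag{15}$$
For $A\in\mathcal K$, maximality and the concavity of $s\mapsto s^{1/k}$ give
$$G(A)\le C_FF(A)^{1/k}\le G(K)-c\,\big(F(K)-F(A)\big).\tag{16}$$

Fix $x_0\in\Gamma$. Use coordinates $(y,z)\in\mathbb R^{d-1}\times\mathbb R$ centred at $x_0$, with the $z$-axis along the inner normal. Locally $K=\{z>\psi(y)\}$, where $\psi$ is convex. Suppose that $D$ is a positive semidefinite matrix with
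$$\psi(y)>\phi(y):=\tfrac12\,y\cdot Dy\qquad\text{for all small }y\ne0.\tag{17}$$
Replace $\psi$ near $0$ by $\psi_\varepsilon=\max(\psi,\phi+\varepsilon)$. For small $\varepsilon>0$ this defines a convex set $A_\varepsilon\in\mathcal K$ contained in $K$. As $\varepsilon\to0$, the new part of the boundary shrinks to $x_0$, and its normals tend to the normal at $x_0$. By (5), (S2) and (S3),
$$G(K)-G(A_\varepsilon)\le\big(a(x_0)b(x_0)+o(1)\big)\int(\psi_\varepsilon-\psi)\,dy .$$
Together with (16), this yields
$$F(K)-F(A_\varepsilon)\le\big(\Theta(x_0)+o(1)\big)\,|K\setminus A_\varepsilon|.\tag{18}$$

### 5.3. The volume constraint

At an exposed point $x_0\in\Gamma$, (17) holds with $D=0$. So (18) gives $\Theta(x_0)\ge1$. By Straszewicz's theorem, exposed points are dense among extreme points. Upper semicontinuity then gives $\Theta\ge1$ at every extreme point in $\Gamma$.

Each $x\in\Gamma$ is a convex combination of extreme points of $\overline K$ lying in $\Sigma(x)$. By Lemma 6, $\Theta\ge1$ on all of $\Gamma$. Comparing (15) with (8) gives $\Theta=1$ a.e. So $K$ is critical.

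### 5.4. The perimeter constraint

Under (17), convexity of $p\mapsto\sqrt{1+|p|^2}$ and integration by parts give
$$F(K)-F(A_\varepsilon)\ge\int\frac{\nabla\phi\cdot\nabla(\psi-\psi_\varepsilon)}{\sqrt{1+|\nabla\phi|^2}}\,dy=(\operatorname{tr}D+o(1))\,|K\setminus A_\varepsilon|.$$
By (18), condition (17) therefore implies $\operatorname{tr}D\le\Theta(x_0)$.

*The boundary is $C^{1,1}$.* Let $h$ be the support function of $K$. By Alexandrov's theorem, $h$ has a second-order expansion at a.e. unit vector $e\ne-e_d$. For such $e$, put $x_0=\nabla h(e)\in\Gamma$ and $R=R(e)=\nabla^2h(e)|_{e^\perp}$. In the local coordinates at $x_0$,
$$p\cdot y-\psi(y)\le\tfrac12\,p\cdot Rp+o(|p|^2)\qquad(p\to0),$$
uniformly in $y$. Taking $p=(R+\delta)^{-1}y$ shows that (17) holds with $D=(R+\delta)^{-1}$, for each $\delta>0$. Let $\delta\to0$ and put $L=\sup\Theta$. We obtain
$$R(e)\ge L^{-1},\qquad \operatorname{tr}R(e)^{-1}\le\Theta(\nabla h(e))\qquad\text{for a.e. }e.\tag{19}$$
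The distributional Hessian of a convex function dominates its pointwise Hessian. Hence $h-|\cdot|/L$ is convex. So $\overline K$ is the Minkowski sum of a convex set and a ball, and $\partial K$ is $C^{1,1}$.

*The inequality $H\le\Theta$ holds a.e. on $\Gamma$.* Let $\eta_j$ be smooth probability densities on $SO(d)$ whose supports shrink to the identity. Put
$$h_j(e)=\int h(Oe)\,\eta_j(O)\,dO .$$
By (19), these are support functions of smooth, positively curved convex bodies $K_j$ converging to $K$. Let $H_j$ be their mean curvatures.

On positive definite matrices, the function
$$R\mapsto\frac1{\operatorname{tr}R^{-1}}=\min\{\operatorname{tr}(X^{\mathsf T}RX):\operatorname{tr}X=1\}$$
is concave and increasing. Consider a point $x_j=\nabla h_j(e_j)\in\partial K_j$, and let $\pi_j$ be the image of $\eta_j\,dO$ under $O\mapsto\nabla h(Oe_j)$. Jensen's inequality and (19) give
$$\frac1{H_j(x_j)}\ge\int\frac1\Theta\,d\pi_j .$$
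In particular $0\le H_j\le L$.

Suppose that $x_j\to x\in\Gamma$. Then $e_j\to n(x)$. Every weak limit of $\pi_j$ is therefore supported on $\Sigma(x)$. Its barycentre is $x$, because $x_j=\int O^{\mathsf T}\nabla h(Oe_j)\,\eta_j\,dO$. The function $1/\Theta$ is lower semicontinuous on $\Gamma$ and, by Lemma 6, convex on $\Sigma(x)$. Hence
$$\limsup_j H_j(x_j)\le\Theta(x).$$
In local graph coordinates, $H_j\to H$ in distributions, since the mean curvature has divergence form and the gradients of the convex graphs converge. Fatou's lemma now gives $H\le\Theta$ a.e. on $\Gamma$.

Comparing (15) with (8) gives $H=\Theta$ a.e. So $K$ is critical, and Theorem B follows from Corollary 4. ∎

## 6. High dimensions and a Nash inequality

**Proof of Theorem C.** Apply Proposition 2 with the half-ball $K=B_1\cap\mathbb H$. Here
$$P_K=\frac{2x_d}{d\omega_d}\big(|x|^{-d}-1\big),\qquad b=\frac{2\xi_d}{\omega_d}.$$
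Comparison with the ball gives $a\le1/d$, so $ab\le2/(d\omega_d)$. Applying (4) to $u_K+x_d^2/2$ gives
$$G_d:=G(K)=\frac1{\omega_d}\int_\Gamma\xi_d^3\,dS=\frac{2\omega_{d-1}}{(d+1)\omega_d}.$$

For a bounded open $\Omega\subset\mathbb H$, put $\ell(\xi)=|\{t>0:t\xi\in\Omega\}|$. Then $\int_\Gamma\ell^d\,d\sigma\le d|\Omega|$. By (6) and Hölder's inequality,
$$G(\Omega)\le G_d^{1-1/d}\Big(\int_\Gamma ab\,\ell^d\,d\sigma\Big)^{1/d}\le G_d^{1-1/d}\Big(\frac{2|\Omega|}{\omega_d}\Big)^{1/d}.$$
Using (F1) for the upper bound and $K$ itself for the lower bound,
$$G_d\,(2/\omega_d)^{1/d}\le C_d\le G_d^{1-1/d}\,(2/\omega_d)^{1/d}.$$
By Stirling's formula, $G_d\sim\sqrt{2/(\pi d)}$ and $\omega_d^{-1/d}\sim\sqrt{d/(2\pi e)}$. Both bounds tend to $1/(\pi\sqrt e)$. ∎

The next result explains why $\varphi$ appears in Theorem A. It is a half-Laplacian analogue of the sharp Nash inequality of Carlen and Loss [6].

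**Corollary 7.** *Every $w\in L^1(\mathbb R)\cap H^{1/2}(\mathbb R)$ satisfies*
$$\|w\|_2^2\le2C_2\,\|w\|_1\,\|\Lambda^{1/2}w\|_2,$$
*and equality holds for $w=v$.*

*Proof.* By symmetric decreasing rearrangement, approximation and scaling, we may assume that $w\in C^{1,1/2}(\mathbb R)$ is even, supported in $[-1,1]$, and strictly decreasing on $[0,1]$. Define $f$ by (1) with $w$ in place of $v$.

Then $f(-x)=-\overline{f(x)}$, and $\operatorname{Re}f<0$ on $(0,\infty)$. Also $\operatorname{Im}f$ is strictly decreasing on $[0,1]$, and $f$ is real and strictly increasing on $[1,\infty)$. So $f$ is injective on $\mathbb R\cup\{\infty\}$. It therefore maps $\mathbb H$ conformally onto a bounded domain $\Omega\subset\mathbb H$, with
$$|\Omega|=\int_{\mathbb H}|f'|^2=\|\Lambda^{1/2}w\|_2^2.$$

As in Section 4, $u_\Omega\circ f+\frac12(\operatorname{Im}f)^2$ is the Poisson integral of $w^2/2$. Evaluating at $iy$ and letting $y\to\infty$ gives $G(\Omega)=\|w\|_2^2/(2\|w\|_1)$. Part 3 of Theorem B gives the inequality. For $w=v$ we have $\Omega=K_*$, so equality holds. ∎

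## Appendix. Numerical bounds for $C_2$

Write $\varphi(\cos\theta)=\sum_{j\ge1}\gamma_j\sin2j\theta$. Since $M=\pi\gamma_1/4>0$, we may normalize $\gamma_1=1$. Put $\gamma_0=0$. Integration gives
$$v(\cos\theta)=\frac12\sum_{j\ge0}\frac{\gamma_{j+1}-\gamma_j}{2j+1}\sin(2j+1)\theta .$$
Regard $\sin n\theta$ as a function of $x=\cos\theta$, extended by zero outside $I$. Then $\Lambda(\sin n\theta)=n\sin n\theta/\sin\theta$ in $I$. Since $|K_*|=\langle v,\Lambda v\rangle$, formula (14) becomes
$$C_2=\frac1\lambda\sqrt{\frac{2S(\gamma)}\pi},\qquad S(\gamma)=\sum_{j\ge0}\frac{(\gamma_{j+1}-\gamma_j)^2}{2j+1}.$$

With $\kappa=\pi/\lambda$, the eigenvalue equation reads $\kappa j\gamma_j=\sum_lB_{jl}\gamma_l$, where
$$B_{jl}=\int_0^\pi\sin2j\theta\,\sin2l\theta\,\sin\theta\,d\theta=\frac{-16jl}{(4j^2-(2l+1)^2)(4j^2-(2l-1)^2)}.$$
As an operator on $\ell^2$, $0\le B\le\pi/2$. In particular $\sum j\gamma_j^2<\infty$.

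Take $\tilde\gamma=(1,\,-0.2439,\,0.0119,\,-0.0022,\,0,\ldots)$. For $j\ge2$ put
$$\rho_j=(B\tilde\gamma)_j-\kappa j\tilde\gamma_j,\qquad w_j=\kappa j-\pi/2>0 .$$
Using $2.75475<\lambda<2.75476$, direct evaluation gives $|\rho_j|<10^{-4}$ for $j=2,3,4$. For $j\ge5$ and $l=2,3,4$, the ratio $B_{jl}/B_{j1}$ decreases to $l$ and is at most $2.64$, $7.07$, $37.2$, respectively. Hence $|\rho_j|\le0.6\,|B_{j1}|$ for $j\ge5$. Also $\sum_{j\ge5}B_{j1}^2/w_j<2.64\cdot10^{-5}$.

The error $e=\gamma-\tilde\gamma$ satisfies $e_1=0$ and $\kappa je_j-(Be)_j=\rho_j$ for $j\ge2$. Multiplying by $e_j$, summing, and using Cauchy–Schwarz gives
$$\epsilon^2:=\sum_{j\ge2}w_je_j^2\le\sum_{j\ge2}\frac{\rho_j^2}{w_j}<0.0031^2 .$$
The equation for $j=2$ gives $1.264\,|e_2|\le10^{-4}+0.241\,\epsilon$, so $|e_2|<0.0007$. Expanding the quadratic form $S$ around $\tilde\gamma$,
$$|S(\gamma)-S(\tilde\gamma)|\le2\big(0.466\,|e_2|+0.04\,\epsilon\big)+2\epsilon^2<0.001 .$$
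Since $S(\tilde\gamma)=1.52887\ldots$, we get $1.5278<S(\gamma)<1.5299$. Therefore $0.3580<C_2<0.3583$. ∎
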